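\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts}
\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}\vskip 0.1in}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\def\proof{\smallskip\noindent{\bf Proof:} }
\def\bZ{{\mathbb Z}}
\def\bF{{\mathbb F}}
\def\Fol{\mbox{\rm F\o l}}

\title{Amenable groups of exponential graded growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract.} Vershik asked whether the lower central factors of a
finitely generated amenable group have subexponentially growing ranks. We show
that the answer is negative. For every $d\geq 2$ there are $d$-generated
elementary amenable groups for which these ranks grow at a rate arbitrarily
close to $d$, the rate of the free group. There are torsion counterexamples as
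well. On the other hand, the answer is positive for groups with F\o lner
function at most $\exp\exp(o(\sqrt n))$.

\section{Introduction}

\begin{definition}
Let $G$ be a finitely generated group, $k$ a field and $I$ the augmentation
ideal of $kG$. The graded growth of $G$ over $k$ is the sequence
$$a_n(G,k)=\dim_k I^n/I^{n+1}\,.$$
Given a finite symmetric generating set $S$, the F\o lner function $\Fol(n)$ is
the least size of a non-empty finite set $F\subseteq G$ with
$|SF\setminus F|\leq |F|/n$.
\end{definition}

We write $\gamma_n(G)$ for the lower central series. In 1982 Vershik
\cite[p.~326]{Ver} asked whether amenability forces the ranks of
$\gamma_n(G)/\gamma_{n+1}(G)$ to grow subexponentially. In algebraic form, the
question is whether $a_n(G,k)$ is subexponential for every amenable $G$; see
\cite{BG} and \cite{Bar}, where it is called Vershik's conjecture. The answer
is positive for groups of subexponential word growth \cite{Gri89} and for
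solvable groups \cite{Lich}. The classical source of exponential graded growth
is the Golod--Shafarevich inequality, and Ershov \cite{Ersh} proved that the
groups satisfying it are non-amenable.

The closest work is the recent paper of Bartholdi \cite{Bar}. He proves that
$\bigoplus I^n/I^{n+1}$ is an amenable algebra if $G$ is amenable. He also
gives an amenable Lie algebra of exponential growth, with a simpler
construction due to Greenfeld and based on \cite{BeGr}. Whether such a Lie
algebra can come from an amenable group is left open there. We prove the
following.

\begin{theorem}

\noindent
\begin{description}
\item{(a)} Let $d\geq 2$ and $1<\lambda<d$. There is a $d$-generated group $G$,
residually torsion-free nilpotent and (locally nilpotent)-by-$\bZ$, hence
amenable, such that $a_n(G,k)\geq\lambda^n$ for every field $k$ and every $n$.
The torsion-free rank of $\gamma_n(G)/\gamma_{n+1}(G)$ is at least $\lambda^n$
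for all large $n$.
\item{(b)} The group in (a) satisfies $\Fol(n)\leq\exp\exp(O(n\log^3 n))$.
\item{(c)} Let $Q$ be an infinite finitely generated residually-$p$ group and
$1<\lambda<2$. There is a residually-$p$ group $G$, generated by $Q$ and one
more element, which is a split extension of a locally finite $p$-group by $Q$
and has $a_n(G,\bF_p)\geq\lambda^n$ for every $n$.
\item{(d)} For every prime $p$, every $d\geq 3$ and $1<\lambda<d$ there is an
amenable, residually finite, $d$-generated torsion $p$-group $G$ with
$a_n(G,\bF_p)\geq\lambda^n$ for every $n$.
\item{(e)} If $\Fol(n)\leq\exp\exp(o(\sqrt n))$, then $a_n(G,k)$ is
subexponential for every field $k$, and so is the minimal number of generators
of $\gamma_n(G)/\gamma_{n+1}(G)$.
\end{description}
\end{theorem}

The range of $\lambda$ in (a) and (d) is optimal. The sequence $a_n$ is
submultiplicative and at most $d^n$. So either $\lim a_n^{1/n}<d$, or
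$a_n=d^n$ for all $n$, and in the second case $G$ is free by the Magnus
embedding.

Our method has a loose parallel in Elek's paper \cite{Elek}, where amenability is studied
through finite dimensional subspaces in place of finite sets, and is shown to
be compatible with very large growth. The augmentation filtration does not see
a F\o lner set, since every group element has leading term $1$. It does see the
subspace spanned by the set, whose leading terms form a graded space of the
same dimension. We impose relations on these subspaces. In one basis the
relations make a group amenable, and in another they are monomial, so that
their effect on the growth can be counted.

The monomial algebra obtained in this way is in the spirit of \cite{BeGr,Bar};
the new step is to lift it to a quotient of a group algebra. Producing groups
from elements $1+y$ goes back to Golod \cite{Gol}. Amenable groups in which
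long runs of conjugates generate nilpotent subgroups occur in
\cite{Gro,OOS,EZ}.

\section{F\o lner subspaces and the augmentation filtration}

Let $Q$ be an infinite finitely generated group, let ${\cal O}$ be $\bZ$ or
$\bF_p$, and let $J$ be the augmentation ideal of $\Lambda={\cal O}Q$.

\begin{definition}
An adapted basis of $\Lambda$ is an ${\cal O}$-basis $e_0=1,e_1,e_2,\dots$
together with integers $\delta_0=0$ and $\delta_j\geq 1$ for $j\geq1$, such
that $J^n$ is the span of $\{e_j:\delta_j\geq n\}$ for every $n$.
\end{definition}

\begin{lemma}\label{cyclic}
Let $Q=\langle g\rangle$ be infinite cyclic and ${\cal O}=\bZ$. Then
$$e_j=g^{-\lfloor j/2\rfloor}(g-1)^j,\qquad \delta_j=j$$
is an adapted basis, and $e_0,\dots,e_{2m}$ span the same subgroup as the
F\o lner set $\{g^{-m},\dots,g^m\}$.
\end{lemma}
\proof
The exponents of $g$ in $e_j$ run from $-\lfloor j/2\rfloor$ to
$\lceil j/2\rceil$, and the two extreme coefficients are $\pm1$. Each $e_j$
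thus brings in one new power of $g$, with coefficient $\pm 1$. This shows that
the $e_j$ form a basis and proves the last assertion. Since $e_j$ generates
$J^j/J^{j+1}\cong\bZ$, a combination of the $e_j$ lies in $J^n$ exactly when it
involves no index below $n$. \qed

\begin{lemma}\label{general}
If $Q$ is residually-$p$, then $\bF_pQ$ has an adapted basis. Moreover
$a_n(Q,\bF_p)\geq1$ for all $n$.
\end{lemma}
\proof
A finite subset of $Q$ embeds in a finite $p$-quotient, whose augmentation
ideal is nilpotent. Hence $\bigcap J^n=0$. Every non-zero element therefore has
a degree, the largest $n$ such that it lies in $J^n$, and a leading term in
$J^n/J^{n+1}$. If $J^n=J^{n+1}$ for some $n$, then $J^n=0$ and $\Lambda$ is
finite dimensional. This is not the case, so $a_n\geq 1$.

List $Q$ as $1=q_0,q_1,\dots$ and let $U_j$ be the span of $q_0,\dots,q_j$. The
degree is bounded on $U_j\setminus\{0\}$. For $j\geq1$ choose
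$e_j\in U_j\setminus U_{j-1}$ of maximal degree $\delta_j$. Then
$\delta_j\geq1$, because $q_j-1$ is a candidate. The leading term of $e_j$ is
not a combination of the leading terms of $e_0,\dots,e_{j-1}$, for otherwise
subtracting the corresponding combination would raise the degree. So the $e_j$
form a basis with independent leading terms. The degree of a combination of
them is then the least degree that occurs in it. \qed

\section{The construction of the algebra}

Fix an adapted basis of $\Lambda$ and positive integers $r$ and $M$. The free
product of ${\cal O}$-algebras $\Lambda*{\cal O}\langle y_1,\dots,y_r\rangle$
has a basis consisting of the monomials
\begin{equation}\label{mono}
e_{j_0}\,y_{i_1}\,e_{j_1}\,y_{i_2}\cdots e_{j_{l-1}}\,y_{i_l}\,e_{j_l}
\qquad(l\geq0)\,.
\end{equation}
The degree of (\ref{mono}) is $l+\delta_{j_0}+\dots+\delta_{j_l}$, and its
inner indices are $j_1,\dots,j_{l-1}$. For $m\geq1$ put
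$$L_m=M\,m^2\,\delta_{2^m}\,.$$

\begin{definition}
A monomial is forbidden if, for some $m\geq1$, it has $L_m$ consecutive inner
indices all smaller than $2^m$. Otherwise it is allowed.
\end{definition}

Multiplying a monomial on either side does not disturb its string of inner
indices. Hence the forbidden monomials span a two-sided ideal. Let $R$ be the
quotient by this ideal. The allowed monomials form a basis of $R$, and
$\Lambda\subseteq R$. Let $Y$ be the ideal of $R$ generated by
$y_1,\dots,y_r$, so that $R=\Lambda\oplus Y$.

\begin{proposition}\label{locnil}
Every finite subset of $Y$ generates a nilpotent subring.
\end{proposition}
\proof
The subset lies in the span of finitely many monomials with $l\geq1$. Let $E$
be the finite set of those $e_j$ that occur in them. Choose $m$ such that $E$
and $E\cdot E$ lie in the span of $\{e_j:j<2^m\}$. A product of $L_m+1$ elements
of the subset is a combination of monomials with at least $L_m$ inner indices,
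all smaller than $2^m$. These monomials are forbidden. \qed

\noindent
Let $R_n$ be the span of the allowed monomials of degree at least $n$, and let
$u_n$ be the number of allowed monomials of degree $n$. Thus $R_n/R_{n+1}$ is a
free ${\cal O}$-module of rank $u_n$, and $\bigcap R_n=0$.

\begin{lemma}\label{filt}
We have $R_n=R_1^n$ for $n\geq1$, and $u_{m+n}\leq u_mu_n$.
\end{lemma}
\proof
The product $e_ie_j$ lies in $J^{\delta_i+\delta_j}$, so it is a combination of
basis elements of degree at least $\delta_i+\delta_j$. This gives
$R_mR_n\subseteq R_{m+n}$. Conversely, $e_j\in J^{\delta_j}$, while $J$ and the
$y_i$ lie in $R_1$. So a monomial of degree $n$ lies in $R_1^n$. It follows that
multiplication maps $(R_m/R_{m+1})\otimes(R_n/R_{n+1})$ onto
$R_{m+n}/R_{m+n+1}$, and the inequality follows. \qed

\begin{proposition}\label{growth}
Suppose that $0<t<1$ and
\begin{equation}\label{cond}
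rt\sum_{j\geq0}t^{\delta_j}>1\,,
\end{equation}
where the sum may be infinite. If $M$ is large enough, then $u_n\geq t^{-n}$
for all $n$.
\end{proposition}
\proof
Choose a finite set $A$ of indices, with $0\in A$, such that
$h=\sum_{j\in A}t^{\delta_j}$ satisfies $rth>1$. Note that $h\geq1$. Let $M$ be
so large that
$$\theta=rth\,(t/h)^{2/M}>1\,.$$
We count some of the monomials with inner indices $j_1,\dots,j_c$ and both
outer indices $0$. Call a position $i\in\{1,\dots,c\}$ marked if it is
divisible by some $L_m$. At a marked position put $j_i=2^m$, where $m$ is the
largest integer such that $L_m$ divides $i$. At the other positions let $j_i$
be any element of $A$. The $c+1$ letters $y$ are arbitrary.

Any $L_m$ consecutive positions contain a multiple of $L_m$, and the index
there is at least $2^m$. So all these monomials are allowed. The total degree
contributed by the marked positions is at most
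$$\sum_{m\geq1}\frac{c}{L_m}\,\delta_{2^m}=\frac cM\sum_{m\geq1}\frac1{m^2}
\leq\frac{2c}M\,.$$
Each marked position contributes at least $1$, so there are at most $2c/M$ of
them. The sum of $t^{\deg}$ over our monomials is therefore at least
$$(rt)^{c+1}\,h^{\,c-2c/M}\,t^{2c/M}=rt\,\theta^c\,.$$
Letting $c\to\infty$ we get $\sum u_nt^n=\infty$, so
$\limsup u_n^{1/n}\geq1/t$. By Lemma \ref{filt} and Fekete's lemma, this upper
limit equals $\inf u_n^{1/n}$. \qed

\noindent
{\bf Remark:} Over $\bF_p$, the F\o lner subspaces of $\Lambda$ reappear in
$R$. Let $V\subseteq\Lambda$ be finite dimensional and let $W$ be the span of
the $y_i$. By Proposition \ref{locnil} there is a largest $l$ with
$(WV)^lW\neq0$. Take a non-zero $w$ in this space. Then $WVw=0$, and
$v\mapsto vw$ is injective on $\Lambda$. So $Vw$ is invariant under the $y_i$
and is as nearly invariant under $Q$ as $V$ is. Hence $R$ is amenable in the
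sense of \cite{Elek} whenever $Q$ is amenable.

\section{The construction of the groups}

By Proposition \ref{locnil} the elements $h_i=1+y_i$ are invertible in $R$. Let
$G$ be the group of units generated by $Q$ and $h_1,\dots,h_r$, and let
$N=G\cap(1+Y)$. The projection $R\to\Lambda$ is the identity on $Q$ and sends
each $h_i$ to $1$. So $G$ is a split extension of $N$ by $Q$.

\begin{proposition}\label{group}

\noindent
\begin{description}
\item{(a)} If ${\cal O}=\bZ$, then $N$ is locally nilpotent, $G$ is residually
torsion-free nilpotent, and $a_n(G,k)\geq u_n$ for every field $k$.
\item{(b)} If ${\cal O}=\bF_p$, then $N$ is a locally finite $p$-group, $G$ is
residually-$p$, and $a_n(G,\bF_p)\geq u_n$.
\end{description}
In both cases $G$ is amenable if $Q$ is.
\end{proposition}
\proof
By Proposition \ref{locnil}, a finite subset of $N$ lies in $1+Y_0$ for some
finitely generated nilpotent subring $Y_0$. The group $1+Y_0$ is nilpotent, and
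it is a finite $p$-group if ${\cal O}=\bF_p$. This proves the assertions on $N$
and on amenability.

We have $G\subseteq1+R_1$. The subgroups $G_n=G\cap(1+R_n)$ form a central
series with trivial intersection, and $f\mapsto f-1$ embeds $G_n/G_{n+1}$ in
the additive group $R_n/R_{n+1}$. So $G/G_n$ is torsion-free nilpotent if
${\cal O}=\bZ$, and a finite $p$-group if ${\cal O}=\bF_p$.

Let $k$ be a field that is an ${\cal O}$-algebra. The homomorphism
$kG\to k\otimes_{\cal O}R$ is onto, since $R$ is generated by $Q$ and the
elements $h_i-1$. It maps $I$ onto $k\otimes R_1$. By Lemma \ref{filt} it maps
$I^n$ onto $k\otimes R_n$, and so $a_n(G,k)\geq u_n$. \qed

\noindent
Part (c) of Theorem 1 follows by taking $r=1$ and $t=1/\lambda>1/2$. Indeed,
Lemma \ref{general} gives $\sum t^{\delta_j}\geq1/(1-t)$, so (\ref{cond})
holds.

For part (d) we may assume that $\lambda>d-1$. Let $\Gamma$ be one of
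Grigorchuk's infinite $2$-generated residually finite torsion $p$-groups of
intermediate growth (see \cite{Gri85} and \cite[Section 1]{Gri14}). It is
amenable. Let $\Phi$ be the free group of rank $d-1\geq2$, and fix a surjection
$\Phi\to\Gamma$. Let $P_c$ be the image of $\Phi$ in the quotient of $\bF_p\Phi$
by the $(c+1)$-st power of the augmentation ideal. This is a finite $p$-group.
Let $Q$ be the image of $\Phi$ in $P_c\times\Gamma$. Then $Q$ is an infinite,
amenable, residually finite torsion $p$-group, and $a_n(Q,\bF_p)=(d-1)^n$ for
$n\leq c$. For $t=1/\lambda$ we have
$$t\sum_{n\geq0}(d-1)^nt^n=\frac{1}{\lambda-(d-1)}>1\,,$$
so (\ref{cond}) holds with $r=1$ when $c$ is large. Propositions \ref{growth}
and \ref{group} give the required group.

\medskip
For the rest of this section let $Q=\langle g\rangle$ and ${\cal O}=\bZ$, with
the basis of Lemma \ref{cyclic}. Then $L_m=Mm^22^m$. Let $r=d-1$, and choose
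$\mu$ with $\max(\lambda,\sqrt d)<\mu<d$. Condition (\ref{cond}) reads
$(d-1)t/(1-t)>1$, that is, $t>1/d$. So we can fix $M$ such that $u_n\geq\mu^n$
for all $n$. By Proposition \ref{group}, the next statement is all that remains
of part (a).

\begin{proposition}
For all large $n$, the torsion-free rank of $\gamma_n(G)/\gamma_{n+1}(G)$ is at
least $\lambda^n$.
\end{proposition}
\proof
Identify the monomial (\ref{mono}) with the word
$x^{j_0}y_{i_1}x^{j_1}\cdots y_{i_l}x^{j_l}$ in the $d$ letters
$x,y_1,\dots,y_r$. Its degree is the length of the word. Since
$e_j\equiv(g-1)^j$ modulo $J^{j+1}$, the graded ring $\bigoplus R_n/R_{n+1}$ is
the quotient of $\bZ\langle x,y_1,\dots,y_r\rangle$ by the span of the forbidden
words, where $x$ is the class of $g-1$.

The map $f\mapsto f-1$ induces homomorphisms
$\gamma_n(G)/\gamma_{n+1}(G)\to R_n/R_{n+1}$, which take group commutators to
ring commutators. The image in degree $n$ therefore contains every Lie bracket
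of length $n$ in $x,y_1,\dots,y_r$.

Order the letters. A Lyndon word is a word that is lexicographically smaller
than all its proper rotations. In the free ring, the standard bracketing of a
Lyndon word $w$ equals $w$ plus an integer combination of greater words of the
same length \cite[Theorem 5.1]{Reu}. By this triangularity, the bracketings of
the allowed Lyndon words of length $n$ remain independent in $R_n/R_{n+1}$. It
suffices to count these words.

Put $\ell=\lceil n/\log_2n\rceil$. If $n$ is large, then $2^m>\ell$ implies
$L_m>\ell(\log_2\ell)^2>n$. Let $w$ be an allowed word of length $n-\ell$. We
claim that every rotation of $wx^\ell$ is allowed. Otherwise some rotation
contains a subword $v$ that begins and ends with a letter $y$ and has $L_m$
inner indices, all smaller than $2^m$. Then $L_m\leq n$, so $2^m\leq\ell$, and
$v$ does not contain $x^\ell$. Hence $v$ lies inside one copy of $w$ in the
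periodic word $wx^\ell wx^\ell\cdots$. This is impossible, as $w$ is allowed.

There are at least $\mu^{n-\ell}$ words $wx^\ell$ of this kind. At most
$nd^{n/2}$ words of length $n$ are proper powers. Every other word has a Lyndon
word among its rotations, and each Lyndon word arises from $n$ words. So the
number of allowed Lyndon words of length $n$ is at least
$$\frac{\mu^{n-\ell}-nd^{n/2}}{n}\,,$$
which exceeds $\lambda^n$ for large $n$. \qed

\noindent
The next proposition is part (b).

\begin{proposition}
For $S=\{g^{\pm1},h_1^{\pm1},\dots,h_r^{\pm1}\}$ we have
$\log\log\Fol(n)=O(n\log^3n)$.
\end{proposition}
\proof
Consider the $q=4nr$ elements $z=g^{-j}y_ig^j$ with $0\leq j<4n$, and let $T$
be the set of all $(1+z)^{\pm1}$. Choose $m$ with $8n\leq2^m<16n$ and put
$c=L_m=O(n\log^2n)$. In a product of the elements $z$, two neighbouring letters
$y$ are separated by a power $g^j$ with $|j|<4n$. By Lemma \ref{cyclic} such a
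power involves only indices smaller than $2^m$. So every product of $c+1$ of
the elements $z$ is zero.

Let $B_\rho$ be the set of products of at most $\rho$ elements of $T$. For
$\rho\geq1$, an element of $B_\rho$ is given by a non-commutative polynomial of
degree at most $c$ in the elements $z$, with constant term $1$. A coefficient in
degree $l\leq c$ is an integer of absolute value at most
$\binom{\rho+l-1}{l}\leq\rho^c$. Therefore
$$|B_\rho|\leq(2\rho^c+1)^{q^{c+1}}\leq(3\rho)^D,\qquad D=c\,q^{c+1}\,.$$
Put $\rho_0=(10nD)^2$. If we had $|B_{\rho+1}|>(1+\frac1{2n})|B_\rho|$ for all
$\rho<\rho_0$, then $\rho_0/(3n)\leq D\log(3\rho_0)\leq8nD^2$, which is false.
So some $B=B_\rho$ with $\rho<\rho_0$ satisfies $|TB\setminus B|\leq|B|/(2n)$.

Let $F$ be the union of the sets $g^jB$ for $0\leq j<4n$. These are disjoint,
because $B\subseteq N$. Since $h_i^{\pm1}g^jB\subseteq g^jTB$, we get
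$$|SF\setminus F|\leq2|B|+4n\,|TB\setminus B|\leq4|B|=|F|/n\,.$$
Finally $|F|\leq4n(3\rho_0)^D$, and $\log D=O(c\log q)=O(n\log^3n)$. \qed

\section{Groups with small F\o lner function}

In this section $G$ is any amenable group with a finite symmetric generating
set $S$. Lengths are taken with respect to $S$, and logarithms are natural. The
first lemma is a version, for chains of subgroups, of inequalities proved for
direct sums by Gromov \cite[Section 6.1]{Gro} and by Erschler and Zheng
\cite{EZ}.

\begin{lemma}\label{chain}
Let $K_0<K_1<\dots<K_m$ be subgroups of $G$. If each $K_i\setminus K_{i-1}$
contains an element $w_i$ of length at most $\ell$, then
$m\leq4\log\Fol(2\ell)$.
\end{lemma}
\proof
Let $F$ be finite and non-empty with $|SF\setminus F|\leq|F|/(2\ell)$. Then
$|w_iF\setminus F|\leq|F|/2$. Let $X$ be a uniformly random element of $F$. By
the chain rule for Shannon entropy,
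$$\log|F|\geq H(K_0X)\geq\sum_{i=1}^mH(K_{i-1}X\mid K_iX)\,.$$
We show that each term is at least $1/4$.

For each coset $C=K_if$ meeting $F$, let $A_C$ be a largest set of the form
$F\cap K_{i-1}f'$ with $f'\in C$. The set $w_iA_C$ lies in $C$ and is disjoint
from $A_C$. Hence
$$2|A_C|\leq|F\cap C|+|(w_iF\setminus F)\cap C|\,,$$
and summing over $C$ gives $\sum|A_C|\leq\frac34|F|$. Put
$\alpha_C=|A_C|/|F\cap C|$. Given $K_iX=C$, no value of $K_{i-1}X$ has
probability above $\alpha_C$, so its entropy is at least
$-\log\alpha_C\geq1-\alpha_C$. The average over $C$ is at least
$1-\sum|A_C|/|F|\geq1/4$. \qed

\noindent
The second lemma is a special case of the Lazard--Leibman theory of polynomial
maps \cite{Leib}. We include its proof.

\begin{lemma}\label{poly}
Let $P$ be nilpotent of class at most $n$ and let $H$ be a group. Let
$\phi:H\to P$ be a pointwise product of constants, homomorphisms and pointwise
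inverses of homomorphisms. Suppose that $\phi$ takes values in a subgroup $K$,
and let $\pi$ be a homomorphism from $K$ to an abelian group. Then the additive
extension of $\pi\phi$ to $\bZ H$ vanishes on the $(n+1)$-st power of the
augmentation ideal.
\end{lemma}
\proof
Fix $f,f_1,\dots,f_{n+1}\in H$ and let $\Omega=\{1,\dots,n+1\}$. For
$\omega\subseteq\Omega$ put $\psi(\omega)=\phi(f\prod_{i\in\omega}f_i)$, with
the factors in increasing order. We must show that
$\sum_\omega(-1)^{|\omega|}\pi\psi(\omega)=0$.

For $a\in P$ and $\alpha\subseteq\Omega$, let $a^\alpha$ be the function of
$\omega$ that equals $a$ if $\omega\supseteq\alpha$ and $1$ otherwise. Then
$\psi$ is a product of functions $a^\alpha$ with $|\alpha|\leq1$, and
$[a^\alpha,b^\beta]=[a,b]^{\alpha\cup\beta}$. List the subsets
$\alpha_1,\alpha_2,\dots$ of $\Omega$ by increasing size. Let $E_i$ be the group
generated by all $a^{\alpha_j}$ with $j\geq i$ and
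$a\in\gamma_{|\alpha_j|}(P)$, where $\gamma_0(P)=P$. By the commutator formula,
$E_{i+1}$ is normal in $E_i$. Since $\psi\in E_1$, there are elements
$a_\alpha\in\gamma_{|\alpha|}(P)$ such that
$$\psi(\omega)=\prod_{\alpha\subseteq\omega}a_\alpha$$
for all $\omega$, with the factors in the listed order. By induction on
$|\alpha|$, every $a_\alpha$ lies in $K$. The alternating sum is therefore
$\pm\pi(a_\Omega)$, and $a_\Omega\in\gamma_{n+1}(P)=1$. \qed

\noindent
We now look for short generators along the derived series, a device familiar
from Wilson's work on growth gaps \cite{Wil}.

\begin{proposition}\label{rank}
Every subgroup of $P=G/\gamma_{n+1}(G)$ can be generated by at most
$4\log\Fol(6n^2)$ elements.
\end{proposition}
\proof
Let $P^{(q)}$ be the derived series of $P$. It is trivial once $2^q>n$. We
claim that for $2^q\leq n$ the group $P^{(q)}/P^{(q+1)}$ is generated by
elements of $P^{(q)}$ of length at most $3n^2$.

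Let $v_0(z)=z$, and let $v_{q+1}$ be the commutator of two copies of $v_q$ in
disjoint sets of variables. The word $v_q$ has $2^q$ variables, and each occurs
$2^q$ times. The values of $v_q$ at conjugates of elements of $S$ form a
conjugation invariant subset of $P$. By induction on $q$, this subset generates
$P^{(q)}$. Fix $s_1,\dots,s_{2^q}\in S$, let $H$ be the direct product of $2^q$
copies of $P$, and put
$$\phi(f_1,\dots,f_{2^q})=
v_q(f_1^{-1}s_1f_1,\dots,f_{2^q}^{-1}s_{2^q}f_{2^q})\,.$$
Apply Lemma \ref{poly} with $K=P^{(q)}$ and $\pi$ the projection onto
$P^{(q)}/P^{(q+1)}$. Modulo the $(n+1)$-st power of its augmentation ideal,
$\bZ H$ is spanned by the tuples whose entries have total length at most $n$.
So every value of $\pi\phi$ is an integer combination of its values at such
tuples. At such a tuple $\phi$ has length at most $2^q(2^q+2n)\leq3n^2$. This
proves the claim.

Starting from the trivial group and going up the derived series, adjoin these
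short generators one at a time, omitting any that do not enlarge the group. We
obtain a strictly increasing subnormal series from $1$ to $P$ with cyclic
factors, say of length $m$. Every subgroup of $P$ is then generated by $m$
elements. Lemma \ref{chain}, applied to the preimage of the series in $G$,
gives $m\leq4\log\Fol(6n^2)$. \qed

\noindent
Suppose now that $\Fol(n)\leq\exp\exp(o(\sqrt n))$. By Proposition \ref{rank},
every subquotient of $G/\gamma_{n+1}(G)$ is generated by $e^{o(n)}$ elements.
This applies to $\gamma_n(G)/\gamma_{n+1}(G)$. It also applies to
$D_n/D_{n+1}$, where $D_n=G\cap(1+I^n)$, because
$\gamma_{n+1}(G)\subseteq D_{n+1}$. Thus
$b_n=\dim_k k\otimes(D_n/D_{n+1})$ is at most $e^{o(n)}$.

By Quillen's theorem \cite{Qui}, $\bigoplus I^n/I^{n+1}$ is the enveloping
algebra of the Lie algebra $\bigoplus k\otimes(D_n/D_{n+1})$, the restricted
one in positive characteristic. The Poincar\'e--Birkhoff--Witt theorem gives
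$$\sum_{n\geq0}a_n(G,k)\,t^n\leq\prod_{n\geq1}(1-t^n)^{-b_n}<\infty
\qquad(0<t<1)\,.$$
Hence $a_n(G,k)$ is subexponential. This is part (e), the last part of
Theorem 1.

\medskip
\noindent
{\bf Remark:} By (b) and (e), Vershik's conjecture holds for all groups with
$\Fol(n)\leq\exp\exp(n^\alpha)$ when $\alpha<1/2$, and fails in this class when
$\alpha>1$. We have not determined the critical exponent, and we do not know
whether there is a finitely presented counterexample.

\begin{thebibliography}{99}
\bibitem{Bar} L. Bartholdi, Amenability of Lie, group and Hopf algebras,
arXiv:2609.10373 (2026).
\bibitem{BG} L. Bartholdi and R. I. Grigorchuk, Lie methods in growth of groups
and groups of finite width, London Math. Soc. Lecture Note Ser. 275 (2000),
1--27.
\bibitem{BeGr} J. P. Bell and B. Greenfeld, Amenability of monomial algebras,
minimal subshifts and free subalgebras, Int. Math. Res. Not. (2023).
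\bibitem{Elek} G. Elek, The amenability and non-amenability of skew fields,
Proc. Amer. Math. Soc. 134 (2006), 637--644.
\bibitem{EZ} A. Erschler and T. Zheng, Isoperimetric inequalities, shapes of
F\o lner sets and groups with Shalom's property $H_{\rm FD}$, arXiv:1708.04730.
\bibitem{Ersh} M. Ershov, Kazhdan quotients of Golod--Shafarevich groups (with
appendices by A. Jaikin-Zapirain), Proc. London Math. Soc. 102 (2011),
599--636.
\bibitem{Gol} E. S. Golod, On nil-algebras and finitely approximable
$p$-groups, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 273--276.
\bibitem{Gri85} R. I. Grigorchuk, Degrees of growth of $p$-groups and
torsion-free groups, Mat. Sb. 126 (1985), 194--214.
\bibitem{Gri89} R. I. Grigorchuk, On the Hilbert--Poincar\'e series of graded
algebras associated with groups, Mat. Sb. 180 (1989), 207--225.
\bibitem{Gri14} R. I. Grigorchuk, On the Gap Conjecture concerning group
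growth, arXiv:1202.6044.
\bibitem{Gro} M. Gromov, Entropy and isoperimetry for linear and non-linear
group actions, Groups Geom. Dyn. 2 (2008), 499--593.
\bibitem{Leib} A. Leibman, Polynomial mappings of groups, Israel J. Math. 129
(2002), 29--60.
\bibitem{Lich} A. I. Lichtman, Growth in enveloping algebras, Israel J. Math.
47 (1984), 296--304.
\bibitem{OOS} A. Yu. Olshanskii, D. V. Osin and M. V. Sapir, Lacunary
hyperbolic groups, Geom. Topol. 13 (2009), 2051--2140.
\bibitem{Qui} D. Quillen, On the associated graded ring of a group ring,
J. Algebra 10 (1968), 411--418.
\bibitem{Reu} C. Reutenauer, Free Lie Algebras, Oxford University Press, 1993.
\bibitem{Ver} A. M. Vershik, Amenability and approximation of infinite groups,
Selecta Math. Soviet. 2 (1982), 311--330.
\bibitem{Wil} J. S. Wilson, The gap in the growth of residually soluble groups,
Bull. London Math. Soc. 43 (2011), 576--582.
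\end{thebibliography}
\end{document}
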